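\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}

\title{The birational Fischer--Grauert problem in positive characteristic}
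\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Over an algebraically closed field of infinite transcendence degree, a family of varieties whose closed fibres are all birational is birationally isotrivial. Bogomolov, B\"ohning and Graf von Bothmer proved this and asked whether the hypothesis on the field is needed. We show that in characteristic $p$, every union of closed subsets of $\A^m_{\F_p}$ which can be listed by an algorithm is the set of fibres birational to a fixed variety in some smooth projective family over $\A^m_{\overline\F_p}$. It follows that their theorem holds over an algebraically closed field of characteristic $p$ if and only if the transcendence degree is infinite. It also follows that birational equivalence of smooth projective varieties over $\overline\F_p$ is undecidable.
\end{abstract}
\maketitle

\section{Introduction}

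Given a family of varieties $\XX\to S$ and a variety $X$, which subsets of $S$ can occur as the set of points whose fibre is equivalent to $X$? And what can be said about the family if this set contains every closed point? When equivalence means isomorphism of compact complex manifolds, Fischer and Grauert \cite{FG} answered the second question: the family is locally trivial. Poczobut \cite{Poc} proved an algebraic version for smooth projective families, and Kraft and Russell \cite{KR} proved a generic version for affine families. The birational version reads as follows.

\begin{thm}[{\cite[Theorem 1.1]{BBG}}]\label{bbg}
Let $k$ be an algebraically closed field of infinite transcendence degree over its prime field. Let $\XX\to S$ be a flat projective family of varieties over a $k$-variety $S$, with all closed fibres birational to $X$. Then the family is \textbf{birationally isotrivial}: after base change to a finite cover $S'$ of a dense open subset of $S$, it is birational to $X\times S'$ over $S'$.
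\end{thm}

All three algebraic results assume infinite transcendence degree, for the same reason. The fibres equivalent to $X$ lie over a countable union of constructible sets, all defined over one finitely generated field, and the assumption provides a closed point which is generic over that field. In \cite[Question 4.2]{BBG} it is asked whether Theorem \ref{bbg} holds over every algebraically closed field.

The answer depends on which countable unions really occur, and little seems to be known about this. For smooth projective families in characteristic zero they are unions of closed sets, by the specialization theorem of Kontsevich and Tschinkel \cite{KT}; see \cite[\S4.1]{NO}. Hassett, Pirutka and Tschinkel \cite{HPT} showed that such a union can be dense without being the whole base, using Noether--Lefschetz loci. We prove that in positive characteristic every effectively given union of closed sets occurs.

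\begin{defn}
A subset $\Sigma\subset\A^m_{\F_p}$ is \textbf{listable} if there is an algorithm which lists finite subsets $I_1,I_2,\ldots$ of $\F_p[s_1,\ldots,s_m]$ with $\Sigma=\bigcup_j V(I_j)$. For a field $k$ of characteristic $p$ and $s\in k^m$, we write $s\in\Sigma$ if $s$ is a zero of some $I_j$.
\end{defn}

\begin{thm}\label{mainthm}
Let $p$ be a prime and let $\Sigma\subset\A^m_{\F_p}$ be listable. There exist a smooth projective variety $X$ over $\overline\F_p$ and a smooth projective morphism $\XX\to\A^m_{\overline\F_p}$ with geometrically connected fibres such that, for every algebraically closed field $k\supset\overline\F_p$ and every $s\in k^m$:
\begin{enumerate}
\item if $s\in\Sigma$, then $\XX_s$ is birational to $X_k$;
\item if $s\notin\Sigma$, then $\XX_s$ is not stably birational to $X_k$.
\end{enumerate}
\end{thm}

Effectivity is necessary. Any $\XX$ and $X$ as above are defined over a finite field, and the existence of mutually inverse rational maps of bounded degree is a computable constructible condition on $s$. So the locus in question is always a union of constructible sets listed by an algorithm. Apart from the choice of the finite field, the only further condition in Theorem \ref{mainthm} is that these sets be closed, which is the condition supplied by \cite{KT} in characteristic zero.

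For example, the set of all points of $\A^m_{\F_p}$ other than the generic point is listable. This settles the question from \cite{BBG} for every algebraically closed field of positive characteristic.

\begin{cor}\label{sharp}
Let $k$ be an algebraically closed field of characteristic $p$. The conclusion of Theorem \ref{bbg} holds for all families over $k$ if and only if $k$ has infinite transcendence degree over $\F_p$. If the transcendence degree is finite, there is a counterexample which is smooth and projective over $\A^1_k$.
\end{cor}

The decidability of birational equivalence is raised in \cite[\S12.4]{Po2}. In positive characteristic we obtain a negative answer, even with one of the two varieties fixed.

\begin{cor}\label{undecidable}
For every prime $p$ there is a smooth projective variety $X$ over $\overline\F_p$ such that no algorithm decides whether a given smooth projective variety over $\overline\F_p$ is birational to $X$.
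\end{cor}

We now outline the proof. In Section \ref{sec:ct} we describe $\Sigma$ by the vanishing of constant terms of powers of Laurent polynomials. These polynomials have unbounded degree, but they are obtained from a fixed one by Frobenius substitutions. The central observation is that in characteristic $p$ such a vanishing is equivalent to the splitting of a cyclic algebra of degree $p$. This gives \emph{projective} schemes $V_s$ over a rational function field which have a rational point exactly when $s\in\Sigma$ (Section \ref{sec:points}). An ordinary existential definition of $\Sigma$ would not suffice, because the later steps specialize rational points.

In Section \ref{sec:smooth} we make the total spaces smooth for all $s$, without resolution of singularities. In Section \ref{sec:quadrics} we pass to fibrations whose generic fibre is rational for $s\in\Sigma$ and has no rational point otherwise. Finally, pulling back to a Moret-Bailly family makes the base of the fibration a stable birational invariant (Section \ref{sec:proof}).

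The construction uses positive characteristic in an essential way, and we do not answer the following part of \cite[Question 4.2]{BBG}.

\begin{question}
Does the conclusion of Theorem \ref{bbg} hold over $\overline{\mathbb Q}$?
\end{question}

\section{Preliminaries}

\subsection{Notation}
We fix $p$ and a listable set $\Sigma\subset\A^m_{\F_p}$, and put
\[
\F=\overline\F_p,\qquad b=p^3,\qquad \ell=b-1.
\]
Thus $\ell>3$, and a power of $p$ is congruent to $1$ modulo $\ell$ exactly when it is a power of $b$. The letter $k$ denotes an arbitrary algebraically closed field containing $\F$. Schemes are over $\F$ unless stated otherwise, and we often suppress base change to $k$. None of our constructions depends on $k$. Varieties are integral, and $\PP(\mathscr E)$ is the bundle of lines in a vector bundle $\mathscr E$.

We use the Lang--Nishimura lemma in the following form.

\begin{lemma}\label{LN}
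Let $W\to Z$ be a proper morphism to a regular integral Noetherian scheme. If the generic fibre has a rational point, then so does every fibre. In particular, if a proper scheme over a field $K$ has a point over the function field of a smooth $K$-variety $Z$ with $Z(K)\neq\emptyset$, then it has a $K$-point.
\end{lemma}
\begin{proof}
A regular system of parameters at $z\in Z$ defines a valuation ring of the function field which dominates $\OO_{Z,z}$ and has the same residue field. Apply the valuative criterion.
\end{proof}

\subsection{Cyclic algebras}\label{cyclic}
Let $K$ be a field of characteristic $p$. For $a\in K$ and $x\in K^\times$, let $[a,x)\in\Br(K)$ be the class of the cyclic algebra of degree $p$ attached to $K[\theta]/(\theta^p-\theta-a)$ and $x$. The symbol is additive in $a$ and multiplicative in $x$. It vanishes exactly when $x$ is a norm from this \'etale algebra, and it satisfies $[a^p,x)=[a,x)$ and $[x,x)=0$; see \cite[XIV, \S5]{Se}.

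Let $\mathrm N_a(w_0,\ldots,w_{p-1})$ be the norm of $\sum w_i\theta^i$. Then $[a,x)=0$ if and only if
\begin{equation}\label{norm}
\mathrm N_a(w_0,\ldots,w_{p-1})=x\,w_p^p
\end{equation}
has a nonzero solution over $K$. Indeed, a nonzero solution with $w_p=0$ exists only when the \'etale algebra is split, and then every element is a norm.

\begin{lemma}\label{residue}
Let $F$ be a field of characteristic $p$ and let $e$ be a power of $p$. Let $a=\sum_{|i|<e}a_i^ex^i$ with $a_i\in F$. Then $[a,x)=0$ in $\Br(F(x))$ if and only if $a_0=\theta^p-\theta$ for some $\theta\in F$.
\end{lemma}
\begin{proof}
Suppose $i\ne0$ and $a_i\neq 0$, and write $i=p^ji'$ with $p\nmid i'$. Since $p^{j+1}$ divides $e$, we have $a_i^ex^i=(\beta^px^{i'})^{p^j}$ for some $\beta\in F^\times$. Hence
\[
i'\,[a_i^ex^i,x)=[\beta^px^{i'},x^{i'})=[\beta^px^{i'},\beta^px^{i'})=0.
\]
It follows that $[a,x)=[a_0,x)$. If $\theta^p-\theta-a_0$ has a root in $F$, this class is zero. Otherwise it defines a constant field extension of $F(x)$ of degree $p$. The order at $x=0$ of a nonzero norm from this extension is divisible by $p$, so $x$ is not a norm.
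\end{proof}

The last preliminary is the construction of Moret-Bailly \cite{MB}; see \cite{RS} for higher-dimensional bases.

\begin{lemma}\label{MB}
For every smooth projective variety $P$ there is a projective abelian scheme $\pi\colon A\to P$ such that $\omega_A$ is the pullback of a very ample line bundle on $P$.
\end{lemma}
\begin{proof}
Choose an embedding $P\subset\PP^n$ for which $\omega_P(p-1)$ is very ample, and a supersingular elliptic curve $E$. The Frobenius kernel of $E^{n+1}$ is $\alpha_p^{n+1}$. The inclusion $\OO_P(-1)\subset\OO_P^{n+1}$ therefore embeds the Frobenius kernel $G$ of the vector group $\OO_P(-1)$ in $E^{n+1}\times P$. Put $A=(E^{n+1}\times P)/G$; it is projective, being finite over $(E^{(p)})^{n+1}\times P$. Both $[\OO_P(-1)\to\OO_P(-p)]$ and $[\OO_P^{n+1}\to\Lie(A/P)]$ represent the Lie complex of $G$. Taking determinants gives $\det\Lie(A/P)=\OO_P(1-p)$, so $\omega_A=\pi^*(\omega_P(p-1))$.
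\end{proof}

\section{Computations as constant terms}\label{sec:ct}

In this section we encode the algorithm listing $\Sigma$ in one Laurent polynomial. Recording a computation in the digits of an integer is a familiar device; see for instance \cite{JM}. Here the integers are exponents, and Frobenius supplies the digit expansion. We write $\ct$ for the constant term with respect to the variables $x_i$.

\begin{prop}\label{constantterm}
There exist $c\geq1$ and
\[
T\in\F_p[s_1,\ldots,s_m,v][x_0^{\pm1},\ldots,x_{c-1}^{\pm1},x_0',\ldots,x_{c-1}']
\]
with the following properties. Let $q$ and $Q$ range over $b,b^2,b^3,\ldots$, and let $T_q$ be obtained from $T$ by substituting $x_i'=x_i^q$.
\begin{enumerate}
\item The exponents of each $x_i$ in $T_q$ lie between $-1$ and $q$.
\item $\ct\bigl(T_q^{(Q-1)/\ell}\bigr)=1$.
\item Put $\gamma_{q,Q}(s,v)=\ct\bigl((1+x_0)\,T_q^{(Q-1)/\ell}\bigr)$. A point $s\in k^m$ belongs to $\Sigma$ if and only if $\gamma_{q,Q}(s,v)=0$ in $k[v]$ for some $q$ and $Q$.
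\end{enumerate}
\end{prop}

Starting the list with $\{1\}$, taking products and allowing repetitions, we may assume that the list $I_1,I_2,\ldots$ is infinite and that $V(I_1)\subset V(I_2)\subset\cdots$. If $I_j=\{h_{j,0},h_{j,1},\ldots\}$, put $h_j=\sum_i h_{j,i}(s)v^i$. For $s\in\Sigma$ we have $h_j(s,v)=0$ for all large $j$. For $s\notin\Sigma$ this holds for no $j$.

\subsection{Weighted machines}
A \textbf{machine} has a finite set of states containing a rest state $\circ$, a disjoint finite set of symbols containing a blank $\square$, and a finite set of instructions $\iota=(\sigma,\alpha,\sigma',\alpha')$. Each instruction has a weight $w(\iota)\in\F_p[s,v]$. The machine works on a circular tape with $n\geq1$ cells, initially blank. The instruction $\iota$ may be used in state $\sigma$ on a cell containing $\alpha$. It writes $\alpha'$, enters state $\sigma'$ and moves to the next cell. We require that the only instruction beginning with $\circ$ be $(\circ,\square,\circ,\square)$, of weight $1$.

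A \textbf{complete run} of length $N$ from a state $\sigma_*$ is a run of $N$ steps which ends in the rest state with a blank tape. Equivalently, it is a sequence of instructions $\iota_j=(\sigma_j,\alpha_j,\sigma_j',\alpha_j')$, $0\le j<N$, with
\begin{equation}\label{run}
\begin{aligned}
(\sigma_0,\ldots,\sigma_{N-1},\circ)&=(\sigma_*,\sigma_0',\ldots,\sigma_{N-1}'),\\
(\alpha_0,\ldots,\alpha_{N-1},\underbrace{\square,\ldots,\square}_n)&=(\underbrace{\square,\ldots,\square}_n,\alpha_0',\ldots,\alpha_{N-1}').
\end{aligned}
\end{equation}
Its \textbf{weight} is $\prod_j w(\iota_j)^{b^j}$.

\begin{lemma}\label{machine}
There is a machine with a state $\sigma_*\ne\circ$ having the following property. For $n,N\geq1$, let $g_{n,N}$ be the sum of the weights of the complete runs of length $N$ from $\sigma_*$ on $n$ cells. Then each $g_{n,N}$ is either $0$ or one of the polynomials $h_j-1$, and $h_j-1$ occurs for infinitely many $j$.
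\end{lemma}
\begin{proof}
Fix a Turing machine which prints $h_1-1,h_2-1,\ldots$ as lists of distinct monomials with coefficients, the exponents being written in base $b$. Let $g_n$ be the last polynomial it has completely printed after $n-1$ steps, or $0$ if there is none. All exponents of $g_n$ are smaller than $b^n$. With a tape divided into finitely many tracks, $g_n$ can be computed on $n$ cells by a deterministic procedure which always halts.

Such a procedure can be carried out on our circular tape once the first cell is marked. The position of the simulated head is recorded on a track, and a move of that head backwards is imitated by shifting all other data one cell forwards during one revolution. Our machine works in three stages, and all weights not mentioned below are $1$.

\textbf{Stage 1.} During the first revolution it marks the first cell and writes in each cell an arbitrarily chosen vector $(d_1,\ldots,d_{m+1})\in\{0,\ldots,b-1\}^{m+1}$, with weight $s_1^{d_1}\cdots s_m^{d_m}v^{d_{m+1}}$. The stage ends on returning to the mark. The possible choices correspond bijectively to the monomials $\mu$ in $s,v$ with all exponents smaller than $b^n$. The weight accumulated so far is $\mu$, and the tape records its exponents.

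\textbf{Stage 2.} On separate tracks the machine computes $g_n$. It then takes the monomials of $g_n$ in turn, aligns their digits with the record of $\mu$, and compares the two in one full revolution. In this way it stores the coefficient of $\mu$ in $g_n$, an element of $\F_p$, in its state. The results of the comparisons affect nothing else.

\textbf{Stage 3.} It erases the tape, the marked cell last, and enters the rest state by an instruction whose weight is the stored coefficient.

The number $N_0$ of steps taken to reach the rest state depends on $n$ but not on $\mu$. Since Frobenius fixes $\F_p$, we obtain $g_{n,N}=0$ for $N<N_0$ and $g_{n,N}=g_n$ for $N\geq N_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constantterm}]
Take the machine of Lemma \ref{machine}. Index the variables $x_i$ by the states other than $\circ$ and the symbols other than $\square$, with $x_0=x_{\sigma_*}$. Put $x_\circ=x_\square=x'_\square=1$ and
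\[
T=\sum_{\iota=(\sigma,\alpha,\sigma',\alpha')}w(\iota)\,\frac{x_{\sigma'}^{\,b}\;x'_{\alpha'}}{x_\sigma\; x_\alpha}.
\]
Property (1) is clear. For $q=b^n$ and $Q=b^N$ we have $(Q-1)/\ell=1+b+\cdots+b^{N-1}$, so
\[
T_q^{(Q-1)/\ell}=\sum_{\iota_0,\ldots,\iota_{N-1}}\ \prod_{j=0}^{N-1}w(\iota_j)^{b^j}\,
\frac{x_{\sigma_j'}^{\,b^{j+1}}\;x_{\alpha_j'}^{\,b^{j+n}}}{x_{\sigma_j}^{\,b^j}\;x_{\alpha_j}^{\,b^j}}.
\]
Multiply a term of this sum by $x_{\sigma_*}$. In both the numerator and the denominator, the exponent of each variable has only the digits $0$ and $1$ in base $b$. By uniqueness of digit expansions, numerator and denominator agree exactly when \eqref{run} holds. Hence $\ct(x_0T_q^{(Q-1)/\ell})=g_{n,N}$.

The same argument with $\circ$ in place of $\sigma_*$ gives (2), since there is exactly one run from $\circ$. Thus $\gamma_{q,Q}=1+g_{n,N}$ is either $1$ or some $h_j$, and infinitely many $j$ occur. This proves (3).
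\end{proof}

\section{Projective schemes with prescribed rational points}\label{sec:points}

Put $K_0=\F(x,y,z_1,z_2)$ and $K=k(x,y,z_1,z_2)$. Our aim is to turn Proposition \ref{constantterm} into the following statement.

\begin{prop}\label{points}
There is a projective morphism $V\to\A^m_{K_0}$ such that, for all $k$ and all $s\in k^m$, we have $V_s(K)\ne\emptyset$ if and only if $s\in\Sigma$.
\end{prop}

We first need equations for the powers of Frobenius. Their use in Diophantine definitions goes back to Pheidas \cite{Ph}; see also \cite{ES}. The version below rests on the usual Mason--Stothers argument, and its equation has no additional solutions at infinity.

\begin{lemma}\label{fermat}
Let $F$ be a field of characteristic $p$. Every $F(z)$-point of the projective curve
\[
C_z:\quad z\,w_0^\ell+(1-z)\,w_1^\ell=w_2^\ell
\]
satisfies $w_0w_1w_2\neq0$. The values of $\phi=z(w_0/w_2)^\ell$ at these points are exactly $z,z^b,z^{b^2},\ldots$.
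\end{lemma}
\begin{proof}
No coordinate vanishes, because none of $z$, $1-z$, $z/(z-1)$ is an $\ell$-th power. If $q$ is a power of $b$, the point $(z^{(q-1)/\ell}:(1-z)^{(q-1)/\ell}:1)$ gives $\phi=z^q$.

For the converse we may assume that $F$ is algebraically closed. Both $\phi/z$ and $(1-\phi)/(1-z)$ are $\ell$-th powers. Comparing orders modulo $\ell$ shows that $\phi$ fixes $0$, $1$ and $\infty$. Write $\phi=\psi^{p^e}$ with $\psi\colon\PP^1\to\PP^1$ separable of degree $d$. The map $\psi$ also fixes these three points, and its ramification index at every other point of $\psi^{-1}\{0,1,\infty\}$ is divisible by $\ell$. Together with the Riemann--Hurwitz formula, this gives
\[
d+2\ \le\ \#\psi^{-1}\{0,1,\infty\}\ \le\ 3+\frac{3(d-1)}{\ell}.
\]
As $\ell>3$, we get $d=1$ and $\psi=z$. Finally $p^e\equiv1\pmod\ell$, so $p^e$ is a power of $b$.
\end{proof}

\subsection{Adjoining equations}
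Call a projective morphism $V\to\A^m_{K_0}$ a \textbf{system}. A \textbf{solution} is a $K$-point of $V$ lying over a point of $k^m$, for some $k$. A \textbf{quantity} is a regular function on an open subset of $V$ which contains all solutions.

Suppose we are given a homogeneous equation in new variables $w_0,\ldots,w_n$ whose coefficients are quantities, regular on such an open subset $V^\circ$. We \textbf{adjoin} the equation by passing to the closure in $V\times\PP^n$ of its zero set in $V^\circ\times\PP^n$. Since every solution of $V$ lies in $V^\circ$, a solution of the new system is exactly a solution of $V$ together with a zero of the equation in $\PP^n(K)$. If $w_j$ vanishes at no solution, the ratios $w_i/w_j$ are new quantities. The case $n=0$ allows us to impose an equality between quantities.

\begin{lemma}\label{frobenius}
Suppose that a system has a quantity whose value at each solution is $z_1^q$, where $q$ is a power of $b$ depending on the solution. Let $u$ be a quantity with values in $k(x,y)$. Then one can adjoin equations so that every solution extends and some quantity has the value $u^q$ at each solution.
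\end{lemma}
\begin{proof}
Adjoin the equations of $C_{z_2+u}$ and $C_{z_1+z_2+u}$. Each of $z_2+u$ and $z_1+z_2+u$ generates $K$ over $k(x,y,z_1)$. By Lemma \ref{fermat} we obtain quantities $(z_2+u)^{q'}$ and $(z_1+z_2+u)^{q''}$, where $q'$ and $q''$ are arbitrary powers of $b$. Impose
\[
(z_1+z_2+u)^{q''}=z_1^q+(z_2+u)^{q'}.
\]
Comparing degrees in $z_1$ and $z_2$ shows that this holds exactly when $q=q'=q''$. So $(z_2+u)^q$ is a quantity. Do the same with $0$ in place of $u$ and subtract.
\end{proof}

\begin{proof}[Proof of Proposition \ref{points}]
Start with $\A^m_{K_0}$ and adjoin two copies of $C_{z_1}$. Raising the functions $\phi$ to the $b$-th power gives quantities $z_1^q$ and $z_1^Q$, where $q$ and $Q$ range independently over $b,b^2,\ldots$. Put $R=qQ$. After finitely many applications of Lemma \ref{frobenius} we have quantities
\[
x_i=x^{R^i},\qquad x_i'=x_i^q\qquad(0\le i<c),\qquad Y=y^{R^c}.
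\]
Let $\Theta$ be the quantity obtained by substituting these $x_i$, $x_i'$ and $v=Y^p$ in $T$.

By Proposition \ref{constantterm}(1), every monomial $\prod x_i^{e_i}$ of $T_q^{(Q-1)/\ell}$ or $x_0T_q^{(Q-1)/\ell}$ has $|e_i|<R$ for all $i$. It becomes $x^{\sum e_iR^i}$. This exponent has absolute value less than $R^c$, and it is zero only if all $e_i$ are zero. Therefore the substitution preserves the constant terms of both polynomials. In particular $\Theta\ne0$ at every solution, by Proposition \ref{constantterm}(2).

By Lemma \ref{frobenius} we may assume that $\Theta^Q$ is a quantity. Adjoin $\Theta w_1^\ell=\Theta^Qw_0^\ell$. The values of the quantity $U=w_1/w_0$ are $\zeta\,\Theta^{(Q-1)/\ell}$ with $\zeta^\ell=1$. Lastly, adjoin the equation \eqref{norm}, in new variables, for
\[
a=Y(1+x)U .
\]
Let $V$ be the resulting system. Then $V_s(K)\neq\emptyset$ if and only if $[a,x)=0$ for some $q$, $Q$ and $\zeta$.

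As a Laurent polynomial in $x$, the element $a$ has coefficients in $k[Y]$, and these are $R^c$-th powers in $F=k(y,z_1,z_2)$. So Lemma \ref{residue} applies with $e=R^c$. The constant term of $a$ is
\[
a_0^e=\zeta\,Y\,\gamma_{q,Q}(s,Y^p).
\]
If $\gamma_{q,Q}(s,v)=0$, then $a_0=0$ and $[a,x)=0$. Otherwise $a_0\in k[y]$ has degree congruent to $1$ modulo $p$. Its pole at $y=\infty$ shows that it is not of the form $\theta^p-\theta$ in $F$, so $[a,x)\ne0$. We conclude by Proposition \ref{constantterm}(3).
\end{proof}

\section{Removing the singularities}\label{sec:smooth}

We have no control over the singularities of $V$. In this section we replace it by a family which is smooth over the whole affine space.

\begin{prop}\label{smoothfamily}
There exist a smooth projective variety $B$, a smooth projective morphism $\VV\to\A^m$ and a morphism $\VV\to B$ such that, for all $s\in k^m$, the map $\VV_s\to B$ has a rational section if and only if $s\in\Sigma$.
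\end{prop}

The idea of deforming equations over an auxiliary variety with very few rational points comes from Poonen \cite{Po1}.

\begin{lemma}\label{smoothing}
Let $M$ be a smooth projective variety, $Z\subset M$ a closed subset, and $M_1,\ldots,M_n\subset M$ smooth closed subvarieties. There is a smooth projective scheme $Z'$ with morphisms $\rho\colon Z'\to M$ and $\tau\colon Z'\to\PP^1$ such that $\rho$ is transversal to every $M_j$ and, for every field $F\supset\F$,
\[
\rho\bigl(\{\xi\in Z'(F(t)) : \tau(\xi)=t\}\bigr)=Z(F(t)).
\]
\end{lemma}
\begin{proof}
Let $Z$ be the zero set of sections $f_1,\ldots,f_r$ of a very ample line bundle $H$, and choose $e>\dim M+r$.

The coordinate ring of the affine elliptic curve $y^2+xy=x^3+t$ over $F(t)$ is a localization of $F[x,y]$. Its Picard group is therefore trivial, so the origin is the only $F(t)$-point of the projective curve. Take a smooth projective surface over $\F$, fibred over $\PP^1$, with this generic fibre. Compose the fibration with $e$ automorphisms of $\PP^1$ chosen so that the resulting sets of critical values are disjoint, and form the fibre product over $\PP^1$. We obtain a smooth projective variety $C$ of dimension $e+1$ and a map $\tau\colon C\to\PP^1$, with a section $C_0\subset C$ which gives the only $F(t)$-point over $t$.

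Choose very ample line bundles $H_1,H_2$ on $C$ such that $\mathscr I_{C_0}\otimes H_1$ is globally generated, and a section $h$ of $H_1\otimes H_2$ which is not identically zero on $C_0$. Define $Z'\subset C\times M$ by
\[
hf_i+g_i=0\quad(1\le i\le r),\qquad
g_i\in\Gamma:=H^0\bigl(C\times M,(\mathscr I_{C_0}\otimes H_1\otimes H_2)\boxtimes H\bigr),
\]
and let $\rho$ be the projection to $M$. The assertion about $F(t)$-points holds for any choice of the $g_i$.

Call $(g_i)\in\Gamma^r$ bad at a point if the $r$ equations vanish there and have dependent differentials. Outside $C_0\times M$ the space $\Gamma$ generates first order jets, so the tuples bad at a given point have codimension $\dim(C\times M)+1$. At a point of $C_0\times M$, the derivatives of the $g_i$ in the $e$ normal directions are arbitrary. The bad tuples there have codimension at least $e-r+1>\dim(C_0\times M)$. Hence a general tuple is nowhere bad, and $Z'$ is smooth of codimension $r$. The same count on each $C\times M_j$ gives transversality.
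\end{proof}

To obtain smoothness for every value of $s$, we also use Abhyankar's observation that in characteristic $p$ critical values can be moved to infinity; compare \cite{Ke}.

\begin{proof}[Proof of Proposition \ref{smoothfamily}]
Embed the scheme $V$ of Proposition \ref{points} in $\A^m\times\PP^n$ over $K_0=\F(\PP^4)$. Let $Z$ be its closure in $M=(\PP^1)^m\times\PP^4\times\PP^n$. Apply Lemma \ref{smoothing} to $Z$ and the subvarieties $\{s_i=\infty\text{ for }i\in J\}$, $J\subset\{1,\ldots,m\}$. We obtain $Z'$, with maps $s_1',\ldots,s_m'\colon Z'\to\PP^1$ coming from the first $m$ factors of $M$.

Apply the lemma again, to $M=\PP^1$ and $Z=M_1=\{0\}$, and call the result $D$. The map $\rho_D\colon D\to\PP^1$ is proper, and smooth along the fibre over $0$. So it has finitely many critical values, none equal to $0$. Choose a nonconstant polynomial $\delta$ which vanishes at the finite critical values and not at $0$. The map $t\mapsto t+(t/\delta(t))^p$ fixes $0$, sends $\infty$ and the roots of $\delta$ to $\infty$, and is \'etale elsewhere. Its composite $\varphi\colon D\to\PP^1$ with $\rho_D$ is therefore smooth over $\A^1$. Moreover, $D$ has $F(t)$-points with $\tau=t$, and $\varphi$ vanishes at all of them.

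Let $\A^1$ act on $\PP^1$ by translations, and put
\[
\VV=\bigl\{(s,\xi,\xi_1,\ldots,\xi_m)\in\A^m\times Z'\times D^m \ :\ s_i'(\xi)=\varphi(\xi_i)+s_i\text{ for all }i\bigr\}.
\]
At a point of $\VV_s$, let $J$ be the set of $i$ with $s_i'(\xi)=\infty$. The differentials of the $s_i'$ with $i\in J$ are independent at $\xi$, and $\varphi$ is smooth at $\xi_i$ for $i\notin J$. Thus the $m$ equations have independent differentials on $Z'\times D^m$, and $\VV\to\A^m$ is smooth.

Map $\VV$ to $B=\PP^4\times(\PP^1)^{m+1}$ using $Z'\to\PP^4$ and the maps $\tau$ of the $m+1$ factors. By Lemma \ref{smoothing}, $\VV_s\to B$ has a rational section if and only if $V_s$ has a $k(B)$-point. Since $k(B)$ is purely transcendental over $K$, Lemma \ref{LN} shows that this is equivalent to $V_s(K)\ne\emptyset$, that is, to $s\in\Sigma$.
\end{proof}

\section{From rational sections to rational fibres}\label{sec:quadrics}

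Next we arrange that a rational section forces the generic fibre to be rational. We combine two classical tools: projection of an intersection of quadrics from a linear subspace, and the leading term argument for anisotropy of quadratic forms.

\begin{prop}\label{fibration}
There exist a smooth projective variety $P$, an integer $d$, a smooth projective morphism $\WW\to\A^m$ with geometrically connected fibres, and a morphism $\WW\to P$ such that for all $s\in k^m$:
\begin{enumerate}
\item $\WW_s\to P$ is dominant and generically smooth;
\item if $s\in\Sigma$, its generic fibre is birational to $\PP^d$ over $k(P)$;
\item if $s\notin\Sigma$, its generic fibre has no $k(P)$-point.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: construction.} Embed $\VV$ in $\A^m\times B\times\PP^{\nu-1}$, with coordinates $u_1,\ldots,u_\nu$ on the last factor. After a Veronese embedding followed by a linear one, we may assume that $\nu\geq2$, that $u_1$ vanishes on $\VV$, and that the ideal sheaf of $\VV$ is generated by sections $f_1,\ldots,f_r$ of $H\boxtimes\OO(2)$ with $H$ very ample on $B$. We include among the $f_a$ the sections $hu_1u_1,\ldots,hu_1u_\nu$ for some nonzero $h\in H^0(B,H)$.

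Divide the coordinates of $\PP^{r\nu-1}$ into $r$ blocks $u^{(1)},\ldots,u^{(r)}$ of length $\nu$. On $\MM_0=\A^m\times B^r\times\PP^{r\nu-1}$, let $f_a^{(j)}$ denote $f_a$ evaluated on the $j$-th factor of $B^r$ and the $j$-th block. Let $H_j$ be the pullback of $H$ from the $j$-th factor. The $f_a^{(j)}$ define a homomorphism
\[
f\colon\mathscr E=\bigoplus_{j=1}^r(H_j^{-1})^{\oplus r}\longrightarrow\OO(2).
\]

We now make its image invertible. Take the fibre product over $\A^m$ of $r$ copies of the blow-up of $\A^m\times B\times\PP^{\nu-1}$ along $\VV$. Over it, take the projective bundle of the direct sum of the $r$ tautological line bundles. This scheme is smooth and projective over $\A^m$ and maps birationally to $\MM_0$. Let $E_j$ be the pullback of the $j$-th exceptional divisor and $D_j$ the divisor where the $j$-th block vanishes. The divisor $\sum(D_j+E_j)$ has simple normal crossings relative to $\A^m$, and the $f_a^{(j)}$ generate the ideal
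\[
\textstyle\sum_j\OO(-2D_j-E_j).
\]
In any characteristic, such a monomial ideal becomes invertible after successively blowing up intersections of components of the divisor and of its total transforms \cite{Go}. All these centres are smooth over $\A^m$. We thus obtain $\MM\to\MM_0$, with $\MM$ smooth and projective over $\A^m$ with geometrically connected fibres, such that $f$ has invertible image on $\MM$. This map is an isomorphism over the open set
\[
\MM^\circ=\{u_1^{(1)}\cdots u_1^{(r)}\ne0\}.
\]

The kernel $\mathscr K$ of $f$ on $\MM$ is a subbundle of $\mathscr E$. Let $P$ be the $r$-fold fibre product of $\PP(\mathscr E)$ over $B^r$, and $\WW$ the $r$-fold fibre product of $\PP(\mathscr K)$ over $\MM$. Then $\WW$ is smooth and projective over $\A^m$ with geometrically connected fibres, and it maps to $P$.

Fix $s$, put $L=k(B^r)$, and trivialize the $H_j$ at the generic point. Write $(t_{ija})_{j,a}$ for the homogeneous coordinates on the $i$-th factor of $P$ over $L$. The generic fibre $W$ of $\WW_s\to P$ maps to the subscheme $Z\subset\PP^{r\nu-1}_{k(P)}$ defined by the quadrics
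\begin{equation}\label{quadrics}
G_i=\sum_{j,a}t_{ija}\,f_a^{(j)}(u^{(j)})\qquad(1\le i\le r),
\end{equation}
and $W\to Z$ is an isomorphism over $Z\cap\MM^\circ$.
\medskip

\textbf{Step 2: proof of (1).} Take a general point of $\MM^\circ_s$. Near it, the functions $u_2^{(j)}/u_1^{(j)}$ are ratios of components of $f$, and they have independent differentials. So there are $r$ linear combinations of the $f_a^{(j)}$ which vanish at the point and have independent differentials along $\PP^{r\nu-1}$. The morphism $\WW_s\to P$ is smooth at the corresponding point of $\WW_s$. As $\WW_s$ is integral, this proves (1) and shows that $W$ is integral.
\medskip

\textbf{Step 3: proof of (2).} Let $s\in\Sigma$. A rational section of $\VV_s\to B$ gives, for each $j$, a nonzero vector $e_j\in L^\nu$ on which all $f_a^{(j)}$ vanish. Its first coordinate is zero. Choose a complement $N_j$ to $e_j$ in $L^\nu$ and write $u^{(j)}=\lambda_je_j+\xi_j$ with $\xi_j\in N_j$. Then
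\[
G_i(u)=\sum_j m_{ij}(\xi)\,\lambda_j+G_i(\xi),\qquad
m_{ij}(\xi)=\sum_a t_{ija}\,(\mathrm d f_a^{(j)})_{e_j}(\xi_j).
\]
For each $j$, one of the forms $(\mathrm d f_a^{(j)})_{e_j}$ is a nonzero multiple of the first coordinate, because the $hu_1u_l$ are among the $f_a$. This form is nonzero on $N_j$. Since the $e_j$ do not involve the variables $t_{ija}$, the polynomial $\det(m_{ij})$ in $t$ and $\xi$ is not zero.

Put $d=r(\nu-1)-1$, so that $\PP(\bigoplus N_j)=\PP^d$. Consider the nonempty open subset of $\PP^d_{k(P)}$ on which this determinant and the first coordinates of all $\xi_j$ are nonzero. Over it, the equations $G_i=0$ determine the $\lambda_j$ uniquely. It is therefore isomorphic to an open subset of $Z\cap\MM^\circ$, hence to an open subset of $W$.
\medskip

\textbf{Step 4: proof of (3).} Suppose that $W$ has a $k(P)$-point. By Lemma \ref{LN} we may specialize \eqref{quadrics} to $t_{ija}=t_j$ for $a=i$ and $t_{ija}=0$ for $a\ne i$, where $t_1,\ldots,t_r$ are independent variables over $L$. Clearing denominators, we obtain vectors $u^{(j)}\in L[t_1,\ldots,t_r]^\nu$, not all zero, with
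\[
\sum_j t_j\,f_i^{(j)}(u^{(j)})=0\qquad(1\le i\le r).
\]
For each nonzero $u^{(j)}$, let $\mu_je_j$ be its leading term in the lexicographic order, where $\mu_j$ is a monomial and $0\ne e_j\in L^\nu$. The monomials $t_j\mu_j^2$ are distinct, as their exponents differ modulo $2$. Choose $j$ for which $t_j\mu_j^2$ is largest. Its coefficient in the $i$-th equation is $f_i^{(j)}(e_j)$, so these elements vanish for all $i$.

Thus the generic fibre of $\VV_s\to B$ has a point over $L=k(B^r)$, where $k(B)$ is embedded by the $j$-th projection. By Lemma \ref{LN} it has a $k(B)$-point, and so $s\in\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{mainthm} and its corollaries}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take $\WW\to P$ and $d$ from Proposition \ref{fibration}, and $\pi\colon A\to P$ from Lemma \ref{MB}. Put
\[
\XX=\WW\times_PA,\qquad X=A\times\PP^d.
\]
Since $\pi$ is smooth and projective with geometrically connected fibres, so is $\XX\to\A^m$. If $s\in\Sigma$, then $\XX_s$ is birational to $X$ by Proposition \ref{fibration}(2).

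Conversely, suppose that $\XX_s$ is stably birational to $X$. For some $n$ there is then a dominant separable rational map $A\times\PP^n\dashrightarrow\XX_s$. By Proposition \ref{fibration}(1), the composite
\[
\psi\colon A\times\PP^n\dashrightarrow\XX_s\longrightarrow A
\]
is also dominant and separable. It is defined outside a subset of codimension at least two, so it induces an injection
\[
\psi^*\colon H^0(A,\omega_A)\longrightarrow H^0\bigl(A\times\PP^n,\Omega^{\dim A}\bigr)=H^0(A,\omega_A).
\]
This injection is bijective for dimension reasons. Since $\omega_A$ is the pullback of a very ample line bundle on $P$, the ratios of its sections generate the subfield $k(P)$ of $k(A)$. Hence $\psi^*$ restricts to an automorphism $\theta$ of $k(P)$.

Regard the generic fibre of $A\times\PP^n\to P$ as a variety over $k(P)$ by means of $\theta$. It is smooth, and the zero section provides it with a rational point. The map $A\times\PP^n\dashrightarrow\XX_s\to\WW_s$ induces a rational map over $k(P)$ from this variety to the generic fibre of $\WW_s\to P$. By Lemma \ref{LN} the latter has a $k(P)$-point. Proposition \ref{fibration}(3) now gives $s\in\Sigma$.
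\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
One implication is Theorem \ref{bbg}. For the other, let $\vartheta_1,\ldots,\vartheta_n$ be a transcendence basis of $k$ over $\F_p$, where $n\geq0$. Apply Theorem \ref{mainthm} to the union $\Sigma$ of all hypersurfaces in $\A^{n+1}_{\F_p}$, and pull $\XX$ back along
\[
\A^1_k\longrightarrow\A^{n+1}_\F,\qquad t\longmapsto(t,\vartheta_1,\ldots,\vartheta_n).
\]
For $t\in k$ these coordinates are algebraically dependent over $\F_p$, so every closed fibre is birational to $X_k$. At the generic point they are algebraically independent. Theorem \ref{mainthm} over $\overline{k(t)}$ then shows that the geometric generic fibre is not even stably birational to $X_{\overline{k(t)}}$. Hence no finite cover of a dense open subset of $\A^1_k$, separable or not, trivializes the family birationally.
\end{proof}

\begin{proof}[Proof of Corollary \ref{undecidable}]
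Enumerate the monic irreducible polynomials $\delta_1,\delta_2,\ldots$ of $\F_p[s]$ effectively, and let $J\subset\mathbb N$ be recursively enumerable but not recursive. Apply Theorem \ref{mainthm} to $\Sigma=\bigcup_{j\in J}V(\delta_j)$. Given $j$, one can compute a root $s\in\F$ of $\delta_j$ and equations for $\XX_s$. This variety is birational to $X$ if and only if $j\in J$.
\end{proof}

\begin{remark}
In Theorem \ref{mainthm}, the variety $X$ can be chosen to depend only on $p$ and $m$. Indeed, let $\Sigma_j\subset\A^m_{\F_p}$ be the set listed by the $j$-th algorithm. Then $\bigcup_j\Sigma_j\times V(\delta_j)$ is listable in $\A^{m+1}_{\F_p}$. The family attached to it realizes every $\Sigma_j$ by restriction to a hyperplane.
\end{remark}

\end{document}
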